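\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

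\begin{document}
\title{Invariant Gibbs measures for the Anderson\\ nonlinear wave equation on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the wave equation on $\R^2$ with a white noise potential and a
renormalized defocusing polynomial nonlinearity of arbitrary degree. Although the
Anderson Hamiltonian on the plane is not bounded from below, we construct an
infinite volume Gibbs measure for almost every realization of the potential. We
then prove that the equation has a unique global flow, defined almost surely for
every initial law that is locally absolutely continuous with respect to a
reference Gaussian measure, and that this flow preserves every Gibbs measure. This
extends a theorem of Barashkov, De Vecchi and Zachhuber on the cubic equation on
the torus.
\end{abstract}

\noindent\textbf{A.M.S. subject classification:} 60H30, 35L71 (Primary); 60H25, 82B44

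\noindent\textbf{Keywords:} Anderson Hamiltonian, nonlinear wave equation, infinite
volume Gibbs measures, quenched disorder

\tableofcontents

\section{Introduction}

The subject of this paper is the statistical equilibrium of the equation
\begin{equation}\label{eq:formal}
 \partial_t^2u+\HH^\omega u+\text{``}P'(u)\text{''}=0,\qquad t\in\R,\ x\in\R^2 .
\end{equation}
Here $\HH^\omega$ is the \emph{Anderson Hamiltonian}, the renormalization of
$-\Delta+\xi$ for a spatial white noise $\xi$, and $P$ is a polynomial of even
degree $n\ge4$ with positive leading coefficient. For a fixed realization $\omega$
of the potential, the equilibrium should be described by the formal measure
\begin{equation}\label{eq:formalmeasure}
 \exp\Big(-\frac12\la\vp,\HH^\omega\vp\ra-\int_{\R^2}P(\vp)\dd x
 -\frac12\int_{\R^2}\psi^2\dd x\Big)\,\mathcal D\vp\,\mathcal D\psi ,
\end{equation}
where $(\vp,\psi)$ stands for $(u,\partial_tu)$.

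Without the potential the problem is well understood. Following Bourgain
\cite{B94,B96}, Oh and Thomann \cite{OT} proved invariance for the Wick ordered
wave equation in two dimensions and in finite volume. On the plane, Barashkov and
Laarne \cite{BL} treated the cubic equation, and Oh, Tolomeo, Wang and Zheng
\cite{OTWZ} treated the damped stochastic equation with any odd power. In both
works the invariant measure is an accumulation point of Gibbs measures on large
tori.

The operator $\HH^\omega$ was constructed on $\T^2$ by Allez and Chouk
\cite{AlCh}; see also \cite{BDM,GUZ,MvZ}. The closest result to ours is due to
Barashkov, De Vecchi and Zachhuber \cite[Theorem 1]{BDZ}. On $\T^2$ and for
$P(z)=z^4/4$, they construct \eqref{eq:formalmeasure} and show that it is invariant
under a global flow, obtained as a limit of regularized flows. The corresponding
parabolic equation was studied, also in finite volume, by Eulry, Mouzard and Robert
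\cite{EMR}, who allow general polynomials, and by Eulry and Mouzard \cite{EM}. On
the whole space the Anderson wave equation was considered in \cite{Ug,Z}, for data
more regular than the samples of \eqref{eq:formalmeasure}. As far as we know,
neither the measure \eqref{eq:formalmeasure} nor its dynamics has been constructed
on $\R^2$.

Two features of the plane stand in the way. The construction in \cite{BDZ} starts
from the Gaussian measure with covariance $(\HH^\omega+K(\omega)+1)^{-1}$, where the
constant $K(\omega)$ makes the operator positive. On $\R^2$ there is no such
constant, because the spectrum of $\HH^\omega$ is almost surely $\R$ \cite{HsL}.
Moreover, for fixed $\omega$ the model is not translation invariant, and the local
norms of the potential are unbounded.

We replace the constant by a function. In Section \ref{sec:AH} we write
\[
 \HH^\omega=A+(V-1),\qquad A=D^*D+1,\qquad Du=e^{X}(\nabla+F)(e^{-X}u),
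\]
with stationary, locally H\"older continuous random fields $X,F,V$, and we identify
$\omega$ with $(X,F,V)$. Let $\mu=\mu^\omega$ be the centered Gaussian measure with
covariance $A^{-1}$ and let $\mu^I$ be the law of white noise. The term $V-1$
becomes part of the interaction,
\begin{equation}\label{eq:b}
 P(z)+\tfrac12(V(x)-1)z^2=\sum_{k=0}^nb_k(x)z^k .
\end{equation}
Fix an even mollifier $\rho\ge0$ supported in $B_{1/4}$ and put
$\rho_\e=\e^{-2}\rho(\cdot/\e)$ for $0<\e\le1$. Define
\[
 \vp_\e^{\circ k}=\He_k(\rho_\e*\vp;a_\e),\qquad
 a_\e=\la\rho_\e,(1-\Delta)^{-1}\rho_\e\ra,\qquad
 U_\e(f)=\sum_{k=0}^n\int f\,b_k\,\vp_\e^{\circ k}\dd x,
\]
where $\He_k(\cdot;a)$ is the Hermite polynomial with variance $a$. As in
\cite{BDZ}, the counterterm $a_\e$ is that of the ordinary free field, so it
depends on neither $x$ nor $\omega$. The limits as $\e\to0$ are denoted by
$\vp^{\circ k}$ and $U(f)$. For a cut-off $g\in C_c^\infty(\R^2;[0,1])$ we obtain
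the probability measure $\nu^\omega_g=\mathcal Z_g^{-1}e^{-U(g)}\mu^\omega$. In
infinite volume we interpret \eqref{eq:formalmeasure} through the
Dobrushin--Lanford--Ruelle condition, in the form used by Guerra, Rosen and Simon
\cite{GRS}.

\begin{definition}\label{def:gibbs}
For an open set $O$, let $\cF_O$ be the $\sigma$-algebra generated by $\vp|_O$. For
a ball $B$ put $\cG_B=\cF_{\R^2\setminus\overline B}$. A probability measure $\nu$
on $\mathcal D'(\R^2)$ is a \emph{Gibbs measure for $\omega$} if for every
$R\in\mathbb N$ there is a $\cG_{B_R}$-measurable function $\Psi_R\ge0$ such that
\begin{equation}\label{eq:DLR}
 \nu=e^{-U(\one_{B_R})}\,\Psi_R\,\mu^\omega\qquad\text{on }\cF_{B_R}.
\end{equation}
\end{definition}

Our first result is that such measures exist. We write $\tau_y$ for translation by
$y$ and $\Ent_O$ for relative entropy on $\cF_O$.

\begin{theorem}\label{thm:measure}
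There are a translation invariant event $\Omega_0$ of probability one and a
measurable family $(\nu^\omega)_{\omega\in\Omega_0}$ such that $\nu^\omega$ is a
Gibbs measure for $\omega$, and $\nu^{\tau_y\omega}=\tau_y\nu^\omega$ for all
$y\in\R^2$. On every bounded open set, $\nu^\omega$ is the limit in total variation
of a sequence of mixtures of the measures $\nu_g^\omega$. For every square $\Lambda$
of side at least one,
\[
 \E\,\Ent_\Lambda(\nu^\omega|\mu^\omega)\le C|\Lambda| .
\]
\end{theorem}

We turn to the dynamics. For a smooth $g:\R^2\to[0,1]$ consider
\begin{equation}\label{eq:NLW}
 \partial_t^2u+Au+\cN_g(u)=0,\qquad
 \cN_g(u)=g\sum_{k=1}^nk\,b_k\,u^{\circ(k-1)} .
\end{equation}
For $g=1$ this is \eqref{eq:formal} with Wick ordered nonlinearity. For compactly
supported $g$ we also consider the regularized equation
\begin{equation}\label{eq:reg}
 \partial_t^2u+Au+\cN_{g,\e}(u)=0,\qquad
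 \cN_{g,\e}(u)=\rho_\e*\Big(g\sum_{k=1}^nk\,b_k\,u_\e^{\circ(k-1)}\Big).
\end{equation}
For $L\in\mathbb N$ fix a cut-off $g_L$ equal to $1$ on $[-2L,2L]^2$ and supported
in $[-3L,3L]^2$. The phase space is
\[
 \cX=H^{-\delta}_\loc(\R^2)\times e^{-X}H^{-1-\delta}_\loc(\R^2),\qquad
 \delta=\frac1{4n}.
\]
A \emph{solution} of \eqref{eq:NLW} is a continuous path in $\cX$ whose Wick powers
exist and which satisfies the equation weakly; see Definition \ref{def:sol}. Call a
probability measure on $\cX$ \emph{admissible} if its restriction to every ball is
absolutely continuous with respect to that of $\mu^\omega\otimes\mu^I$.

\begin{theorem}\label{thm:main}
For almost every $\omega$ there are a Borel set $\cA^\omega\subset\cX$ and a one
parameter group $(\Phi_t)_{t\in\R}$ of Borel bijections of $\cA^\omega$ with the
following properties.
\begin{enumerate}[\upshape(i)]
\item For $z\in\cA^\omega$, the path $t\mapsto\Phi_tz$ is the unique global
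solution of \eqref{eq:NLW} with $g=1$ and initial value $z$.
\item The set $\cA^\omega$ has full measure for every admissible measure.
\item For every Gibbs measure $\nu$ for $\omega$, in particular for $\nu^\omega$,
the measure $\nu\otimes\mu^I$ is invariant under $\Phi_t$ for all $t\in\R$.
\item For almost every $z$ with respect to any admissible measure, the following
holds whenever $R,T>0$ and $L\ge R+T$. For all small $\e$, equation \eqref{eq:reg}
with $g=g_L$ and initial value $z$ has a unique solution $u^{L,\e}$ on $[-T,T]$.
If $u$ is the solution in {\upshape(i)}, then
\[
 \lim_{\e\to0}\ \sup_{|t|\le T}\|u^{L,\e}(t)-u(t)\|_{H^{1-\delta}(B_R)}=0 .
\]
\end{enumerate}
\end{theorem}

Compared with \cite{BDZ}, the volume is infinite and the degree is arbitrary. The
proof also applies to $\T^2$, where it gives the limiting flow of \cite{BDZ} and
the invariance of its Gibbs measure for every $P$ (Theorem \ref{thm:torus}).
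Parts (ii) and (iii) require no moment bound and no condition at spatial infinity.
For example, (ii) allows one to add to the Gaussian data any element of
$e^XH^1_\loc\times L^2_\loc$. Part (iii) does not require $\nu$ to be the limit of
any particular finite volume approximation. It also holds for $X=0$, $F=0$, $V=1$,
that is, for all Gibbs measures of the ordinary $P(\Phi)_2$ model.

The proof of Theorem \ref{thm:measure} rests on the identity
$D(\chi u)=\chi Du+u\nabla\chi$, whose error term does not involve the potential.
It yields a checkerboard estimate for $\mu^\omega$, of the kind found in
\cite{GRS}, with an exponent independent of $\omega$. Together with a version of
Nelson's estimate that is polynomial in the local size of $\omega$, this shows that
the mean entropy of $\nu_g^\omega$ grows at most like the volume. We then use
entropy compactness as in lattice statistical mechanics \cite{Ge}, taking limits
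jointly in the field and the disorder in the spirit of Aizenman and Wehr \cite{AW}.

For Theorem \ref{thm:main} we freeze the field outside a ball and let finitely many
modes inside it evolve. This preserves each Gibbs measure exactly. Freezing the
exterior goes back to the work of Lanford, Lebowitz and Lieb on anharmonic lattices
\cite{LLL}. The compactness method of Albeverio and Cruzeiro \cite{AC} (see also
\cite{AFS}) then gives solutions in the ball for all times, and uniqueness in light
cones allows us to glue them. Neither the coupling with the free field constructed
in \cite{BDZ} nor stochastic quantization is needed.

\begin{remark}
We do not claim that the Gibbs measure is unique, or that $\nu^\omega_{g_L}$
converges without averaging. The flow $\Phi_t$ is the same for all Gibbs measures.
\end{remark}

Section \ref{sec:prel} contains the facts we need about the operator and the
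Gaussian measure. Theorem \ref{thm:measure} is proved in Section \ref{sec:measure}.
Section \ref{sec:local} deals with uniqueness and with the convergence of
approximations, and Section \ref{sec:global} completes the proof of Theorem
\ref{thm:main}. Product estimates are collected in Appendix \ref{app}.

\medskip\noindent\textbf{Notation.} Balls and squares are open, squares have sides
parallel to the axes, and $B_R$ is centered at the origin. We write $W^{s,r}$ for
Bessel potential spaces, $H^s=W^{s,2}$, and $\cC^s$ for H\"older--Besov spaces. Put
$\cC^{1-}_\loc=\bigcap_{s<1}\cC^s_\loc$. The restriction norm on a ball $B$
satisfies, by the Hahn--Banach theorem,
\begin{equation}\label{eq:restr}
 \|w\|_{H^s(B)}=\sup\{\la w,h\ra:\ h\in C_c^\infty(B),\ \|h\|_{H^{-s}}\le1\}.
\end{equation}
Hermite polynomials are defined by $e^{tz-at^2/2}=\sum_k\He_k(z;a)t^k/k!$. The
symbols $\mathbb P,\E$ refer to the potential, and $\E_\lambda$ is integration
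against a measure $\lambda$. Measurability with respect to $\cF_O$ is understood up
to $\mu$-null sets. The constants $c,C>0$ may change from line to line.

\section{Preliminaries}\label{sec:prel}

\subsection{The Anderson Hamiltonian and its wave propagator}\label{sec:AH}

We use the exponential transform of Hairer and Labb\'e \cite{HL} and, as in
\cite{MvZ}, work with the quadratic form. Let $G(x)=-(2\pi)^{-1}\zeta(x)\log|x|$,
where $\zeta\in C_c^\infty(B_{1/4})$ is radial and equals $1$ near the origin. Then
$-\Delta G=\delta_0+\gamma$ with $\gamma\in C_c^\infty(B_{1/4})$. Put
\[
 \xi_\e=\rho_\e*\xi,\quad X_\e=-G*\xi_\e,\quad c_\e=\E|\nabla X_\e(0)|^2,\quad
 Z_\e=c_\e-|\nabla X_\e|^2-\gamma*\xi_\e .
\]
For $v,w\in C_c^\infty$, integration by parts gives
\begin{equation}\label{eq:formeps}
 \la(-\Delta+\xi_\e+c_\e)(e^{X_\e}v),e^{X_\e}w\ra
 =\int e^{2X_\e}(\nabla v\cdot\nabla w+Z_\e vw)\dd x .
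\end{equation}
By \cite[Corollary 1.2, Proposition 1.3 and their proofs]{HL}, for every small
$\kappa>0$ the pair $(X_\e,Z_\e)$ converges in probability in
$\cC^{1-\kappa}_\loc\times\cC^{-\kappa}_\loc$ to a stationary pair $(X,Z)$ whose
local norms have moments of all orders. Thus $Y=e^{2X}Z\in\cC^{-\kappa}_\loc$ is
well defined, and $Y=-\operatorname{div}(\nabla G*Y)-\gamma*Y$. Set
\[
 F=e^{-2X}\,\nabla G*Y,\qquad V=-|F|^2-e^{-2X}\,\gamma*Y,\qquad
 D(e^Xv)=e^X(\nabla v+Fv).
\]
Then \eqref{eq:formeps} converges to $\mathcal E(e^Xv,e^Xw)$, where
\[
 \mathcal E(u,h)=\int(Du\cdot Dh+Vuh)\dd x .
\]
This is the form of the Anderson Hamiltonian. For $u\in e^XH^1_\loc$, the identity
$\HH^\omega u=f$ means that $\mathcal E(u,h)=\la f,h\ra$ for all
$h\in e^XC_c^\infty$.

By the Schauder estimates, $X,F,V\in\cC^{1-}_\loc$. From now on $\Omega$ is the set
of all triples $\omega=(X,F,V)$ of this regularity, and $\mathbb P$ is the
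translation invariant law just constructed. It is convenient to allow a variable
mass $m\in\cC^{1-}_\loc$ with $m\ge1$, replacing $V-1$ by $V-m$ in \eqref{eq:b}.
Except in Section \ref{sec:torus}, we take $m=1$. For a ball or square $\Lambda$
let
\begin{equation}\label{eq:N}
 N_\Lambda=2+\sum_{f\in\{e^X,e^{-X},F,V,m\}}\|f\|_{\cC^{3/4}(\Lambda+B_1)} .
\end{equation}
Since $X$ is Gaussian, Fernique's theorem and the bounds above show that
$N_\Lambda$ has moments of all orders. The law $\mathbb P$ is used only in Section
\ref{sec:construction}. In particular, we prove Theorem \ref{thm:main} for every
$\omega\in\Omega$.

Let $\cH$ be the Hilbert space of those $u\in e^XH^1_\loc$ for which
\[
 \|u\|_\cH^2=\int(|Du|^2+mu^2)\dd x<\infty .
\]
For bounded Lipschitz $\chi$ we have
\begin{equation}\label{eq:leibniz}
 D(\chi u)=\chi Du+u\nabla\chi ,
\end{equation}
so $e^XC_c^\infty$ is dense in $\cH$. The form $\|\cdot\|_\cH^2$ is closed and
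densely defined on $L^2$. We denote its self-adjoint operator by $A\ge1$, and put
\[
 S(t)=\frac{\sin(t\sqrt A)}{\sqrt A},\qquad \dot S(t)=\cos(t\sqrt A).
\]
Part (c) of the next lemma is the finite speed of propagation, which was studied
for the Anderson wave equation in \cite{Z}.

\begin{lemma}\label{lem:linear}
\begin{enumerate}[\upshape(a)]
\item Let $\chi\in C_c^\infty$ and $0<\theta<1$. Multiplication by $\chi$ is
bounded from $\mathcal D(A^{\theta/2})$ to $H^\theta$, and $\chi S(t)\chi$ is
bounded from $H^{\theta-1}$ to $H^\theta$ uniformly in $t$.
\item If $h\in\mathcal D(A)$ is supported in a ball $B$, then
$\|e^{-X}h\|_{H^{1+\delta}}\le C_{B,\omega}\|Ah\|_{L^2}$.
\item For $h\in L^2$, the functions $S(t)h$ and $\dot S(t)h$ are supported within
distance $|t|$ of $\supp h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Multiplication by $\chi e^{-X}$ maps $L^2$ to $L^2$ and
$\cH=\mathcal D(A^{1/2})$ to $H^1$. By interpolation it maps
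$\mathcal D(A^{\theta/2})$ to $H^\theta$, and Lemma \ref{lem:prod}(a) removes the
factor $e^{-X}$. By duality, $\chi$ maps $H^{\theta-1}$ to
$\mathcal D(A^{(\theta-1)/2})$, the dual of $\mathcal D(A^{(1-\theta)/2})$. The
second claim now follows from the spectral theorem.

(b) The function $v=e^{-X}h\in H^1$ satisfies
$\int e^{2X}\nabla v\cdot\nabla w=\int(f_1\cdot\nabla w+f_0w)$ for all compactly
supported $w\in H^1$, where
\[
 f_1=-e^{2X}Fv,\qquad f_0=e^XAh-e^{2X}\big(F\cdot(\nabla v+Fv)+mv\big).
\]
Write $f^y=f(\cdot+y)-f$ for $|y|\le1$, and normalize $\|Ah\|_{L^2}=1$. Then
$\|v\|_{H^1}+\|f_0\|_{L^2}\le C$ and $\|f_1^y\|_{L^2}\le C|y|^{1/2}$. Testing with
$w=(v^y)^{-y}$ and using the H\"older continuity of $e^{2X}$ gives
$\|\nabla v^y\|_{L^2}^2\le C|y|^{1/2}\|\nabla v^y\|_{L^2}$. Hence $\nabla v$ is
bounded in $B^{1/2}_{2,\infty}\subset H^\delta$.

(c) Let $u(t)=S(t)h$ and $d=\dist(x_0,\supp h)>0$. Let
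$\vartheta(t,x)=\vartheta_0(|x-x_0|+t)$ for $t\ge0$, where $\vartheta_0$ is smooth,
nonincreasing, positive on $[0,d)$ and zero on $[d,\infty)$. If $h$ is replaced by
$\one_{[1,M]}(A)h$, then $u$ is smooth with values in $\cH$, and \eqref{eq:leibniz}
gives
\[
 \frac{\mathrm d}{\mathrm dt}\int\vartheta(\dot u^2+|Du|^2+mu^2)
 =\int\partial_t\vartheta\,(\dot u^2+|Du|^2+mu^2)
 -2\int\dot u\,\nabla\vartheta\cdot Du\le0,
\]
because $\partial_t\vartheta=-|\nabla\vartheta|$. Letting $M\to\infty$, the
weighted energy is nonincreasing for the original $h$ as well. It vanishes at
$t=0$, so $u(t)=\dot u(t)=0$ on $\{|x-x_0|<d-t\}$. Negative times follow by
symmetry.
\end{proof}

\subsection{Gaussian measures and a checkerboard estimate}

Since $0\le A^{-1}\le1$, the Gaussian measure $\mu$ exists on $\mathcal S'(\R^2)$.
It depends measurably on $\omega$, because $\la f,A^{-1}f\ra$ is the supremum of
$2\la f,e^Xv\ra-\|e^Xv\|_\cH^2$ over a fixed countable set of $v\in C_c^\infty$.
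Let $h\mapsto I_h$ be the linear isometry from $\cH$ to $L^2(\mu)$ determined by
$I_{A^{-1}f}=\la\vp,f\ra$ for $f\in C_c^\infty$. The $\sigma$-algebra $\cF_O$ is
generated by the $I_h$ with $h$ in
\[
 \cH[O]=\overline{A^{-1}C_c^\infty(O)}=\{u\in\cH:\ u=0\text{ a.e. in }O\}^\perp .
\]
For a ball $B$ put $\cH_0(B)=e^XH^1_0(B)\subset\cH$. The following is Nelson's
Markov property in our setting.

\begin{lemma}\label{lem:markov}
If $\Psi\in L^1(\mu)$ is $\cG_B$-measurable, so is $\E_\mu[\Psi|\cF_B]$.
\end{lemma}

\begin{proof}
We have $\cH[\R^2\setminus\overline B]^\perp=\cH_0(B)$. This space is orthogonal to
$\cH[B]^\perp$, since the form is local. Hence
$\cH=\cH_0(B)\oplus\cH_\partial\oplus\cH[B]^\perp$ for a closed subspace
$\cH_\partial$. The three summands generate independent $\sigma$-algebras. The
first two generate $\cF_B$ and the last two generate $\cG_B$. Conditioning $\Psi$
on $\cF_B$ integrates out the third and leaves a function of the second.
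\end{proof}

We shall use the following Gaussian form of the Brascamp--Lieb inequality, due to
Chen, Dafnis and Paouris \cite[Theorem 1(i)]{CDP}. Let $(\eta_1,\dots,\eta_l)$ be
jointly Gaussian centered vectors with block covariance matrix $T=(T_{ij})$. If
$T\le p\operatorname{diag}(T_{11},\dots,T_{ll})$, then the expectation of
$\prod_jf_j(\eta_j)$ is at most $\prod_j\|f_j(\eta_j)\|_{L^p}$ for all measurable
$f_j\ge0$.

\begin{lemma}\label{lem:checker}
Let $(\Lambda_j)$ be the squares of a grid of side $\ell\ge1$. For finitely many
nonnegative $\cF_{\Lambda_j}$-measurable functions $f_j$, and for every probability
measure $\lambda$,
\begin{equation}\label{eq:checker}
 \E_\mu\prod_jf_j\le\prod_j\|f_j\|_{L^{27}(\mu)},\qquad
 \sum_j\Ent_{\Lambda_j}(\lambda|\mu)\le27\,\Ent(\lambda|\mu).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi_j$ be the orthogonal projection of $\cH$ onto $\cH[\Lambda_j]$, and let
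$\chi_j=(1-\dist(\cdot,\Lambda_j))_+$. Since $u-\chi_ju$ vanishes on $\Lambda_j$,
we have $\Pi_ju=\Pi_j(\chi_ju)$. Almost every point lies in the support of at most
nine $\chi_j$. By \eqref{eq:leibniz} and $m\ge1$,
\[
 \sum_j\|\Pi_ju\|_\cH^2\le\sum_j\|\chi_ju\|_\cH^2
 \le3\sum_j\int_{\supp\chi_j}(|Du|^2+mu^2)\le27\|u\|_\cH^2 .
\]
By duality, $\|\sum_jh_j\|_\cH^2\le27\sum_j\|h_j\|_\cH^2$ for
$h_j\in\cH[\Lambda_j]$. This is the covariance condition above with $p=27$. It
proves the first inequality when each $f_j$ depends on finitely many $I_h$.
Martingale convergence extends it to bounded $f_j$, and monotone convergence to all
$f_j$.

For the second inequality assume $\Ent(\lambda|\mu)<\infty$, and let $f_j$ be the
density of $\lambda$ on $\cF_{\Lambda_j}$. For any finite set of indices, the
entropy inequality gives
\[
 \frac1{27}\sum_j\E_\lambda\log f_j\le\Ent(\lambda|\mu)+\log\E_\mu\prod_jf_j^{1/27}.
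\]
The last term is nonpositive by the first inequality.
\end{proof}

We also recall two consequences of hypercontractivity \cite[Chapters 5 and 6]{Ja}.
If $Y$ belongs to the sum of the Wiener chaoses of order at most $n$, then
\begin{equation}\label{eq:hyper}
 \|Y\|_{L^r(\mu)}\le C_{n,r}\|Y\|_{L^2(\mu)},\qquad
 \mu\big(|Y|>t\|Y\|_{L^2(\mu)}\big)\le C_ne^{-c_nt^{2/n}} .
\end{equation}

\section{A Gibbs measure in infinite volume}\label{sec:measure}

In this section $\Lambda$ is a ball or a square, and $\lesssim$ denotes an
inequality up to a factor $CN_\Lambda^C$. The constant $C$ may depend on the size
of $\Lambda$, but not on its position or on $\omega$.

\subsection{Estimates on the covariance}

For $\e,\e'\in(0,1]$ put $\rho^x_\e=\rho_\e(\cdot-x)$ and
\[
 \Sigma_{\e,\e'}(x,y)=\la\rho_\e^x,A^{-1}\rho^y_{\e'}\ra,\qquad G_\e=\rho_\e*G,
 \qquad G_{\e,\e'}=\rho_{\e'}*G_\e .
\]
We set $G_0=G$ and $\bar\e=\max(\e,\e')$. For $0<\theta\le1$ we have the elementary
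bounds
\begin{equation}\label{eq:G}
\begin{gathered}
 |G_\e(z)-G(z)|+|z|\,|\nabla G_\e(z)-\nabla G(z)|\le C_\theta(\e/|z|)^\theta,\\
 |G_{\e,\e'}(z)-G(z)|\le C_\theta(\bar\e/|z|)^\theta .
\end{gathered}
\end{equation}
They follow from the mean value theorem when $|z|$ exceeds the mollification scale,
and from scaling otherwise. On compact surfaces the Green function of the Anderson
Hamiltonian is studied in \cite{BDM,EMR}. Here we need constants that depend only
on the nearby potential, and only polynomially.

\begin{lemma}\label{lem:cov}
There is a function $\Gamma$ such that, for $x,y\in\Lambda$,
\[
 |\Gamma(x,y)|\lesssim1,\qquad
 |\Sigma_{\e,\e'}(x,y)-G_{\e,\e'}(x-y)-\Gamma(x,y)|\lesssim\bar\e^{1/8}.
\]
\end{lemma}

\begin{proof}
Write $G^x_\e=G_\e(\cdot-x)$ and $\gamma^x_\e=(\rho_\e*\gamma)(\cdot-x)$. We compare
$A^{-1}\rho_\e^x$ with $h^x_\e=e^{X-X(x)}G^x_\e$. Since
$-\Delta G^x_\e=\rho^x_\e+\gamma^x_\e$,
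\[
 r^x_\e(w):=(h^x_\e,e^Xw)_\cH-\la\rho^x_\e,e^Xw\ra
 =\int(\alpha^x_\e\cdot\nabla w+\beta^x_\e w),
\]
where
\begin{align*}
 \alpha^x_\e&=e^{-X(x)}\big[(e^{2X}-e^{2X(x)})\nabla G^x_\e+e^{2X}FG^x_\e\big],\\
 \beta^x_\e&=e^{2X-X(x)}\big[F\cdot\nabla G^x_\e+(|F|^2+m)G^x_\e\big]
 +e^{X(x)}\gamma^x_\e+(e^{X(x)}-e^X)\rho^x_\e .
\end{align*}
Define $\alpha^x_0,\beta^x_0,r_0^x$ by the same formulas without mollification,
omitting the last term of $\beta_\e^x$. All these functions are supported in
$x+B_1$. The omitted term has $L^{4/3}$ norm $\lesssim\e^{3/4}\e^{-1/2}$. Now use
\eqref{eq:G} with $\theta=1/8$ and the $\cC^{3/4}$ bound on $e^{2X}$. Since
$|z|^{-3/8}\in L^4(B_1)$ and $|z|^{-9/8}\in L^{4/3}(B_1)$, we get
\[
 \|\alpha^x_0\|_{L^4}+\|\beta^x_0\|_{L^{4/3}}\lesssim1,\qquad
 \|\alpha^x_\e-\alpha^x_0\|_{L^4}+\|\beta^x_\e-\beta^x_0\|_{L^{4/3}}
 +\|G_\e-G\|_{W^{1,4/3}}\lesssim\e^{1/8}.
\]
On $x+B_1$ we have $H^1\subset W^{1,4/3}\subset L^4$. Hence $r^x_\e$ is bounded,
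and converges at rate $\e^{1/8}$, in the dual of $W^{1,4/3}(x+B_1)$. Moreover
$\|w\|_{H^1(x+B_1)}\lesssim\|e^Xw\|_\cH$. So the same bounds hold in $\cH$ for the
vectors $\hat r^x_\e$ defined by $(\hat r^x_\e,e^Xw)_\cH=r^x_\e(w)$.

By construction $A^{-1}\rho^x_\e=h^x_\e-\hat r^x_\e$. Using this at both points
gives
\[
 \Sigma_{\e,\e'}(x,y)=\la\rho^x_\e,h^y_{\e'}\ra-e^{-X(x)}r^y_{\e'}(G^x_\e)
 +(\hat r^x_\e,\hat r^y_{\e'})_\cH .
\]
The last two terms are $\lesssim1$ and converge at rate $\bar\e^{1/8}$. The first
equals
\[
 G_{\e,\e'}(x-y)+(\rho_\e*f^y_{\e'})(x),\qquad f^y_{\e'}=(e^{X-X(y)}-1)G^y_{\e'} .
\]
By \eqref{eq:G}, $\|f^y_{\e'}-f^y_0\|_{L^\infty}\lesssim(\e')^{1/8}$. Also
$\|f^y_0\|_{\cC^{1/2}}\lesssim1$, because $f_0^y$ is the product of a truncated
logarithm centered at $y$ and a $\cC^{3/4}$ function vanishing at $y$. Therefore
$|(\rho_\e*f^y_{\e'})(x)-f^y_0(x)|\lesssim\bar\e^{1/8}$, which completes the proof.
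\end{proof}

\subsection{Renormalized powers and exponential integrability}

\begin{proposition}\label{prop:wick}
Let $0\le k\le n$ and $0<s<1$. There is $c=c(n,s)>0$ such that the following hold.
\begin{enumerate}[\upshape(a)]
\item For $f\in L^2(\Lambda)$ and $0<\e'\le\e\le1$,
\[
 \|\la\vp^{\circ k}_\e,f\ra\|_{L^2(\mu)}\lesssim\|f\|_{L^2},\qquad
 \|\la\vp^{\circ k}_\e-\vp^{\circ k}_{\e'},f\ra\|_{L^2(\mu)}\lesssim\e^c\|f\|_{L^2}.
\]
\item Almost surely under $\mu$, $\vp_\e^{\circ k}$ converges in $W^{-s,4}_\loc$ to
a limit $\vp^{\circ k}$ as $\e\to0$. For $\chi\in C_c^\infty$ the random variable
\[
 \|\chi\vp^{\circ k}\|_{W^{-s,4}}
 +\sup_{0<\e\le1}\e^{-c}\|\chi(\vp_\e^{\circ k}-\vp^{\circ k})\|_{W^{-s,4}}
\]
belongs to $L^r(\mu)$ for all $r<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\sigma_\e(x)=\Sigma_{\e,\e}(x,x)$ and $d_\e=\sigma_\e-a_\e$. The kernel of
$(1-\Delta)^{-1}$ differs from $G$ by a $C^1$ function, so $a_\e-G_{\e,\e}(0)$
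converges at rate $\e$. By Lemma \ref{lem:cov}, $|d_\e|\lesssim1$ and $d_\e$
converges uniformly on $\Lambda$ at rate $\e^{1/8}$. The generating function of the
Hermite polynomials gives
\[
 \vp_\e^{\circ k}=\sum_{2j\le k}c_{k,j}\,d_\e^{\,j}\He_{k-2j}(\rho_\e*\vp;\sigma_\e),
 \qquad c_{k,j}=\frac{k!}{2^jj!(k-2j)!}.
\]
By Wick's theorem,
\[
 \E_\mu[\vp_\e^{\circ k}(x)\vp_{\e'}^{\circ k}(y)]
 =\sum_{2j\le k}c_{k,j}^2(k-2j)!\,d_\e(x)^jd_{\e'}(y)^j\,\Sigma_{\e,\e'}(x,y)^{k-2j}.
\]
Apply Lemma \ref{lem:cov} and \eqref{eq:G} with $\theta=s/(2n)$. On
$\Lambda\times\Lambda$ the last expression is $\lesssim|x-y|^{-s}$, and its distance
from its limit as $\bar\e\to0$ is $\lesssim\bar\e^\theta|x-y|^{-s}$. Thus
$Y=\vp_\e^{\circ k}-\vp_{\e'}^{\circ k}$ satisfies
\begin{equation}\label{eq:kernel}
 |\E_\mu[Y(x)Y(y)]|\lesssim\e^\theta|x-y|^{-s}\qquad(\e'\le\e).
\end{equation}
Part (a) follows by Schur's test.

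For (b), choose $\Lambda\supset\supp\chi$; constants may now depend on $\omega$,
$\chi$ and $r$. Let $\mathcal J_s\ge0$ be the kernel of $(1-\Delta)^{-s/2}$. By
\eqref{eq:kernel},
\[
 \E_\mu|\mathcal J_s*(\chi Y)(z)|^2\le C\e^\theta\iint_{\Lambda\times\Lambda}
 \mathcal J_s(z-x)\mathcal J_s(z-y)|x-y|^{-s}\dd x\dd y .
\]
The integral is at most $\int\mathcal J_{2s}(w)|w|^{-s}\dd w<\infty$, and it decays
exponentially in $z$. For $r\ge4$, Minkowski's inequality and \eqref{eq:hyper} give
$\|\chi Y\|_{L^r(\mu;W^{-s,4})}\le C\e^{\theta/2}$.

Differentiating in $\e$ and using $A^{-1}\le1$, we can also bound this norm by
$C(\e-\e')(\e')^{-M}$ for some $M=M(n)\ge1$. Use the first bound if
$\e-\e'\ge\e^{2M}/2$ and the second otherwise. This yields
\[
 \|\chi Y\|_{L^r(\mu;W^{-s,4})}\le C|\e-\e'|^{\theta/(4M)} .
\]
Since $r$ is arbitrary, Kolmogorov's continuity criterion in the parameter $\e$
proves (b).
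\end{proof}

Taking $k=1$ shows that $\mu$ is carried by $H^{-s}_\loc$ for all $s>0$. Let $f$ be
bounded with bounded support. By part (a), \eqref{eq:hyper} and the Borel--Cantelli
lemma, $U_{1/j}(f)$ converges almost surely as $j\to\infty$. We take the limit as
the definition of $U(f)=U_0(f)$, which makes it jointly measurable in
$(\omega,\vp)$. It is linear in $f$, and
\begin{equation}\label{eq:U}
 \|U(f)\|_{L^2(\mu)}\lesssim\|f\|_{L^2}\qquad\text{if $f=0$ outside }\Lambda .
\end{equation}
If $f$ vanishes almost everywhere outside an open set $O$, then $U(f)$ is
$\cF_O$-measurable. This is clear when $\supp f$ is a compact subset of $O$, and
the general case follows from \eqref{eq:U}.

Next we follow Nelson's argument (see \cite[Chapter V]{Si}), keeping track of the
dependence on $\omega$.

\begin{lemma}\label{lem:nelson}
Let $0\le f\le\one_\Lambda$ and $p>0$. Then $\log\E_\mu e^{-pU_\e(f)}\lesssim1$
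uniformly in $f$ and $\e\in[0,1]$, with a constant depending on $p$.
\end{lemma}

\begin{proof}
Write $N=N_\Lambda$. The polynomial $\sum_kb_k(x)\He_k(z;a_\e)$ has a fixed
positive leading coefficient. Since $n\ge4$, for $x\in\Lambda$ its coefficient of
$z^i$ is bounded by $C(N+a_\e)^{(n-i)/2}$. By Young's inequality the polynomial is
at least $-C(N+a_\e)^{n/2}$. Since $a_\e\le C(1+|\log\e|)$, there is $C_1$ such that
\[
 U_\e(f)\ge1-t_j\quad\text{for }\e\ge e^{-j},\qquad t_j=C_1\big(N(1+j)\big)^{n/2}.
\]
For $\e\ge e^{-j}$ the event $\{U_\e(f)<-t_j\}$ is empty. For smaller $\e$ it
implies $|U_\e(f)-U_{e^{-j}}(f)|>1$. Proposition \ref{prop:wick}(a) and
\eqref{eq:hyper} therefore give, for every $J\in\mathbb N$,
\[
 \E_\mu e^{-pU_\e(f)}\le e^{pt_J}+C\sum_{j\ge J}\exp\big(pt_{j+1}-cN^{-C}e^{cj}\big).
\]
Take $J=\lceil C_2\log N\rceil$, so that $N\le e^{j/C_2}$ for $j\ge J$. If $C_2$ is
large, the sum is bounded independently of $N$. Finally $t_J\le CN^C$.
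\end{proof}

In particular $\nu_g^\omega$ is well defined. By uniform integrability, it is the
limit in total variation of the normalized measures $e^{-U_\e(g)}\mu$.

\subsection{Construction of the measure}\label{sec:construction}

Define
\[
 \bar\nu_L^\omega=\frac1{4L^2}\int_{[-L,L]^2}\nu^\omega_{\tau_zg_L}\dd z .
\]
All our constructions commute with translations, so
$\tau_y\nu_g^\omega=\nu^{\tau_y\omega}_{\tau_yg}$. Consequently
\begin{equation}\label{eq:almostcov}
 \|\tau_y\bar\nu^\omega_L-\bar\nu_L^{\tau_y\omega}\|_{\mathrm{TV}}\le C|y|/L
 \qquad\text{for all }\omega\in\Omega,\ y\in\R^2 .
\end{equation}

\begin{lemma}\label{lem:entropy}
For every square $\Lambda$ of side $\ell\ge1$ and every $L\in\mathbb N$, we have
$\E\Ent_\Lambda(\bar\nu^\omega_L|\mu^\omega)\le C\ell^2$.
\end{lemma}

\begin{proof}
Let $g=g_L$ and divide $[-3L,3L]^2$ into $36L^2$ unit squares $\Lambda_j$. Then
$U(g)=\sum_jU_j$, where $U_j=U(g\one_{\Lambda_j})$ is
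$\cF_{\Lambda_j}$-measurable. We use Jensen's inequality twice, followed by
\eqref{eq:checker}, \eqref{eq:U} and Lemma \ref{lem:nelson}:
\begin{align*}
 \Ent(\nu_g^\omega|\mu^\omega)
 &\le\log\E_\mu e^{-2U(g)}-2\log\mathcal Z_g
 \le\log\E_\mu e^{-2U(g)}+2\,\E_\mu U(g)\\
 &\le\sum_j\Big(\frac1{27}\log\E_\mu e^{-54U_j}+2\,\E_\mu U_j\Big)
 \le C\sum_jN_{\Lambda_j}^C .
\end{align*}
Hence $\E\Ent(\nu_g^\omega|\mu^\omega)\le CL^2$. By convexity of the entropy,
stationarity of $\mathbb P$ and the second inequality in \eqref{eq:checker},
\begin{align*}
 \E\Ent_\Lambda(\bar\nu_L^\omega|\mu^\omega)
 &\le\frac1{4L^2}\int_{\R^2}\E\Ent_{\Lambda-z}(\nu^\omega_g|\mu^\omega)\dd z\\
 &=\frac1{4L^2}\int_{[0,\ell)^2}\E\sum_{j\in\mathbb Z^2}
 \Ent_{\Lambda-z-\ell j}(\nu^\omega_g|\mu^\omega)\dd z
 \le\frac{27\ell^2}{4L^2}\,CL^2 .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
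Let $\mathbf M(\mathrm d\omega,\mathrm d\vp)
=\mathbb P(\mathrm d\omega)\mu^\omega(\mathrm d\vp)$. Let $f_{L,R}$ be the
$\mathbf M$-conditional expectation of $\mathrm d\bar\nu_L^\omega/\mathrm d\mu^\omega$
given $\omega$ and $\vp|_{B_R}$. For almost every $\omega$, this is the density of
$\bar\nu_L^\omega$ on $\cF_{B_R}$. By Lemma \ref{lem:entropy},
\[
 \sup_L\int f_{L,R}\log f_{L,R}\dd\mathbf M<\infty ,
\]
so $(f_{L,R})_L$ is uniformly integrable. By the Dunford--Pettis theorem and a
diagonal argument, along a subsequence $f_{L,R}$ converges weakly in
$L^1(\mathbf M)$ to some $f_R$, for all $R\in\mathbb N$.

By Mazur's lemma, for each $i$ there is a finite convex combination of the
$f_{L,i}$ with $L\ge i$ at distance at most $2^{-i}$ from $f_i$ in
$L^1(\mathbf M)$. Taking conditional expectations shows that, for $R\le i$, the
same combination of the $f_{L,R}$ is within $2^{-i}$ of $f_R$. Let
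$\tilde\nu_i^\omega$ be the corresponding combination of the $\bar\nu^\omega_L$. Its
weights do not depend on $\omega$.

Let $\Omega_0$ be the set of $\omega$ for which $\tilde\nu_i^\omega$ converges in
total variation on every $\cF_{B_R}$. Since $\sum2^{-i}<\infty$, we have
$\mathbb P(\Omega_0)=1$. For $\omega\in\Omega_0$ the limits form a consistent family
of probability measures on the Polish spaces $H^{-\delta}_\loc(B_R)$. By
Kolmogorov's extension theorem they define a measure $\nu^\omega$ on
$H^{-\delta}_\loc(\R^2)$, which is measurable in $\omega$. By \eqref{eq:almostcov},
$\Omega_0$ is translation invariant and $\nu^{\tau_y\omega}=\tau_y\nu^\omega$. The
entropy bound follows from Lemma \ref{lem:entropy} by convexity, lower
semicontinuity and Fatou's lemma.

It remains to check \eqref{eq:DLR}. Fix $\omega\in\Omega_0$ and $B=B_R$. The
functions $f\in L^1(\cF_B,\mu)$ for which $fe^{U(\one_B)}$ is $\cG_B$-measurable
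form a closed linear subspace. If $g=1$ on $B$, the density of $\nu_g^\omega$ on
$\cF_B$ is
\[
 \mathcal Z_g^{-1}e^{-U(\one_B)}\,
 \E_\mu\big[e^{-U(g\one_{\R^2\setminus\overline B})}\,\big|\,\cF_B\big],
\]
and it lies in this subspace by Lemma \ref{lem:markov}. This applies to $\tau_zg_L$
for $z\in[-L,L]^2$ and $L\ge R$. Hence the subspace contains the densities of
$\tilde\nu_i^\omega$ for $i\ge R$, and therefore that of $\nu^\omega$.
\end{proof}

\section{Local solutions}\label{sec:local}

From now on $\omega\in\Omega$ is fixed and constants may depend on it. Let $O$ be a
ball $B_R$ or $\R^2$. We write $e^{-X}H^{-1-\delta}_\loc(O)$ for the space of linear
functionals $\psi$ on $e^XC_c^\infty(O)$ such that
\[
 e^X\psi:\ f\mapsto\la\psi,e^Xf\ra
\]
belongs to $H^{-1-\delta}_\loc(O)$, with the topology carried over from that space.
White noise is realized on it by letting $\la\psi,e^Xf\ra$ be centered Gaussian
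with variance $\|e^Xf\|_{L^2}^2$. This is the measure $\mu^I$. Put
\begin{align*}
 \cX(O)&=H^{-\delta}_\loc(O)\times e^{-X}H^{-1-\delta}_\loc(O),\\
 \cT(O)&=\{h\in\mathcal D(A):\ \supp h\text{ is a compact subset of }O,\ Ah\in H^\delta\}.
\end{align*}
The space $\cX(O)$ is Polish. For $h\in\cT(O)$ we have $\supp Ah\subset\supp h$. By
Lemma \ref{lem:linear}(b), the pairings $\la\vp,Ah\ra$ and
$\la\psi,h\ra=\la e^X\psi,e^{-X}h\ra$ are continuous on $\cX(O)$. They are also
continuous in $h$ for the separable norm $\|Ah\|_{H^\delta}$, when the support of
$h$ is kept in a fixed compact set.

\begin{definition}\label{def:sol}
Let $J\ni0$ be an interval and $f\in L^1_\loc(J;H^{-\delta}_\loc(O))$. A path
$(u,\dot u)\in C(J;\cX(O))$ \emph{solves $(\partial_t^2+A)u=f$ in $O$} if for all
$t\in J$
\begin{align}
 \la u(t)-u(0),h\ra&=\int_0^t\la\dot u(s),h\ra\dd s,&&h\in e^XC_c^\infty(O),
 \label{eq:weak1}\\
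 \la\dot u(t)-\dot u(0),h\ra&=\int_0^t\big(\la f(s),h\ra-\la u(s),Ah\ra\big)\dd s,
 &&h\in\cT(O).\label{eq:weak2}
\end{align}
It is a \emph{solution of \eqref{eq:NLW} in $O$} if, for $1\le k\le n-1$, the
functions $u_\e^{\circ k}$ converge in $L^1_\loc(J;W^{-\delta,4}_\loc(O))$ as
$\e\to0$, and the above holds with $f=-\cN_g(u)$. It is a \emph{solution of
\eqref{eq:reg}} if the above holds with $O=\R^2$ and $f=-\cN_{g,\e}(u)$.
\end{definition}

For $g=1$, the contribution of $V-1$ in \eqref{eq:weak2} combines with
$\la u,Ah\ra$ to give $\la u,\HH^\omega h\ra$. So this is a weak formulation of
\eqref{eq:formal}. The restriction of a solution to a smaller ball is again a
solution.

\subsection{Uniqueness in light cones}

\begin{lemma}[Duhamel formula]\label{lem:duhamel}
Suppose that $(\partial_t^2+A)w=f$ in $B_R$ and $(w,\dot w)(0)=0$. Then, for
$t\in J$ with $|t|<R$ and $h\in C_c^\infty(B_{R-|t|})$,
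\begin{equation}\label{eq:duhamel}
 \la w(t),h\ra=\int_0^t\la f(s),S(t-s)h\ra\dd s .
\end{equation}
\end{lemma}

\begin{proof}
Let $t>0$. First take $h\in\bigcap_j\mathcal D(A^j)$ with compact support in
$B_{R-t}$, and put $v(s)=S(t-s)h$ for $0\le s\le t$. By Lemma \ref{lem:linear}, $v$
is a smooth path in $\cT(B_R)$, supported in a fixed compact set, and $v''=-Av$. By
density, \eqref{eq:weak1} also holds for test functions in $\cT(B_R)$. Hence
\[
 s\mapsto\la\dot w(s),v(s)\ra-\la w(s),v'(s)\ra
\]
is absolutely continuous with derivative $\la f(s),v(s)\ra$. It equals $0$ at $s=0$
and $\la w(t),h\ra$ at $s=t$. This gives \eqref{eq:duhamel} for such $h$.

Next let $h\in e^XC_c^\infty(B_{R-t})$, and let $\eta_\sigma$ be an even, compactly
supported mollifier on $\R$ at scale $\sigma$. The function
\[
 h_\sigma=\int\eta_\sigma(s)\dot S(s)h\dd s=\hat\eta_1(\sigma\sqrt A)h
\]
lies in $\bigcap_j\mathcal D(A^j)$ and tends to $h$ in $\cH$. For small $\sigma$ it
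is supported in a fixed compact subset of $B_{R-t}$, by Lemma \ref{lem:linear}(c).
Both sides of \eqref{eq:duhamel} are continuous for the $H^\delta$ norm on functions
with such supports, so the formula holds for $h$. Finally, $h\in C_c^\infty(B_{R-t})$
is the $H^\delta$ limit of $e^X\rho_\e*(e^{-X}h)$.
\end{proof}

\begin{proposition}\label{prop:unique}
Let $(u,\dot u)$ and $(v,\dot v)$ be solutions of \eqref{eq:NLW} in $B_R$ with the
same initial value. Then at each time $t\in J$ with $|t|<R$ they coincide on
$B_{R-|t|}$.
\end{proposition}

\begin{proof}
By symmetry we consider $t\ge0$. Let $w=v-u$, fix $r<R$ and $T\in J\cap[0,r)$, and
choose $\chi\in C_c^\infty(B_R)$ equal to $1$ on $B_r$. For $0\le t\le T$ put
$y(t)=\|w(t)\|_{H^{1-\delta}(B_{r-t})}\in[0,\infty]$. By \eqref{eq:restr}, $y$ is
lower semicontinuous, hence measurable.

For $h\in C_c^\infty(B_{r-t})$ and $0\le s\le t$, Lemma \ref{lem:linear} shows that
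$S(t-s)h$ has compact support in $B_{r-s}$ and that
$\|S(t-s)h\|_{H^\delta}\le C\|h\|_{H^{\delta-1}}$. Lemma \ref{lem:duhamel} then
gives
\begin{equation}\label{eq:y}
 y(t)\le C\int_0^t\|\cN_g(v(s))-\cN_g(u(s))\|_{H^{-\delta}(B_{r-s})}\dd s .
\end{equation}
The right-hand side is finite by the definition of a solution, so $y$ is bounded.

Choose a sequence $\e_j\to0$ along which the Wick powers of $u(s)$ and $v(s)$
converge in $W^{-\delta,4}_\loc(B_R)$ for almost every $s$. For such $s$, extend
$w(s)|_{B_{r-s}}$ to $\tilde w\in H^{1-\delta}$ with norm at most $2y(s)$. Wick
powers are local, so $\cN_g(v(s))=\cN_g(u(s)+\tilde w)$ on $B_{r-s}$. By Lemma
\ref{lem:shift}, the integrand in \eqref{eq:y} is at most
\[
 C\big(y(s)+y(s)^{n-1}\big)\sum_{j=0}^{n-2}\|\chi u^{\circ j}(s)\|_{W^{-\delta,4}} .
\]
The sum is integrable in $s$ and $y$ is bounded. Gronwall's lemma gives $y=0$.
Letting $r\uparrow R$, we find $u=v$ in the cone. Then $\dot u=\dot v$ there by
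\eqref{eq:weak1}.
\end{proof}

\subsection{Convergence of approximations}

\begin{proposition}\label{prop:approx}
Let $g$ have compact support, and let $u$ be a solution of \eqref{eq:NLW} in $\R^2$
on $[-T,T]$. For all small $\e$, equation \eqref{eq:reg} has a unique solution
$u^\e$ on $[-T,T]$ with the same initial value, and $u^\e-u\to0$ in
$C([-T,T];H^{1-\delta}_\loc)$.
\end{proposition}

\begin{proof}
If $u^\e$ is a solution, Lemma \ref{lem:duhamel} shows that $w=u^\e-u$ satisfies
\begin{equation}\label{eq:w}
 w(t)=-\int_0^tS(t-s)\big[\cN_{g,\e}(u+w)-\cN_g(u)\big](s)\dd s .
\end{equation}
Conversely, the bracket has fixed compact support. By Lemma \ref{lem:linear}(a),
the integral is continuous with values in $\mathcal D(A^{(1-\delta)/2})$ and $C^1$
with values in $\mathcal D(A^{-\delta/2})$. By the spectral theorem it satisfies
\eqref{eq:weak1} and \eqref{eq:weak2}, with the bracket as forcing. So
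\eqref{eq:w} is equivalent to \eqref{eq:reg}.

Let $B$ be any ball containing $\supp g+\overline{B_1}$. For fixed $\e$, the map
$w\mapsto\cN_{g,\e}(u(s)+w)$ is Lipschitz on bounded subsets of $H^{1-\delta}(B)$,
with values in $L^2$, uniformly in $s$. Hence \eqref{eq:w} has a unique maximal
solution, which continues as long as $y(t)=\|w(t)\|_{H^{1-\delta}(B)}$ is bounded.

Take $\chi\in C_c^\infty$ equal to $1$ on $B$. By Definition \ref{def:sol},
\[
 r_\e=\|\cN_{g,\e}(u)-\cN_g(u)\|_{L^1([-T,T];H^{-\delta})}\to0,
\]
and $\beta_\e(s)=\sum_{j\le n-2}\|\chi u_\e^{\circ j}(s)\|_{W^{-\delta,4}}$ is
bounded in $L^1([-T,T])$. As long as $y\le1$, Lemmas \ref{lem:linear}(a) and
\ref{lem:shift} give
\[
 y(t)\le Cr_\e+C\Big|\int_0^t\beta_\e(s)y(s)\dd s\Big| .
\]
Thus $y\le Cr_\e$, with $C$ independent of $\e$. For small $\e$ the value $1$ is
never reached, which proves the proposition.
\end{proof}

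\section{Globalization and invariance}\label{sec:global}

\subsection{Approximation by finite dimensional systems}

\begin{proposition}\label{prop:stationary}
Let $B=B_R$ and let $g:\R^2\to[0,1]$ be smooth. Let
$\lambda=e^{-U(g\one_B)}\Psi\mu$ be a probability measure, where $\Psi\ge0$ is
$\cG_B$-measurable. Then there is a probability measure on $C(\R;\cX(B))$, carried
by solutions of \eqref{eq:NLW} in $B$, whose marginal at every time is the
restriction of $\lambda\otimes\mu^I$ to $B$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction.} Take $\chi\in C_c^\infty(\R^2;[0,1])$ equal to $1$ on $B$
and write $U=U(g\chi)$. Since $U-U(g\one_B)$ is $\cG_B$-measurable, we have
$\lambda=e^{-U}\Psi'\mu$, where $\Psi'$ is a Borel function of
$\vp|_{\R^2\setminus\overline B}$. Splitting according to the integer part of
$\Psi'$ represents $\lambda$ as a countable mixture of measures of the same form
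with bounded $\Psi'$. The conclusion is stable under countable mixtures, so we
assume that $\Psi'$ is bounded. Then $\mathrm d\lambda/\mathrm d\mu\in L^2(\mu)$ by
Lemma \ref{lem:nelson}, and
\begin{equation}\label{eq:transfer}
 \|\cdot\|_{L^r(\lambda)}\le C\|\cdot\|_{L^{2r}(\mu)}\qquad(1\le r<\infty).
\end{equation}

\emph{Step 2: the finite dimensional flow.} The embedding $\cH_0(B)\subset L^2(B)$
is compact. Let $(e_j)$ be an orthonormal basis of $L^2(B)$ consisting of
eigenfunctions of the form $\|\cdot\|_\cH^2$ on $\cH_0(B)$, with eigenvalues
$\kappa_j$. The projection $\Pi_M$ onto $E_M=\operatorname{span}(e_1,\dots,e_M)$ is
orthogonal in both spaces, and it tends strongly to the identity in both.

Denote by $\psi(h)$, $h\in L^2$, the Wiener integrals of the white noise. For
$j\le M$ set
\[
 q_j=\kappa_j^{-1}I_{e_j}(\vp),\quad p_j=\psi(e_j),\qquad
 \vp^\perp=\vp-\sum_{j\le M}q_je_j,\quad\psi^\perp=\psi-\sum_{j\le M}p_je_j .
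\]
Under $\mu\otimes\mu^I$, the $q_j$ and $p_j$ are independent Gaussian variables
with variances $\kappa_j^{-1}$ and $1$. Since $\E_\mu[I_h\la\vp,f\ra]=\la h,f\ra$,
they are also independent of $(\vp^\perp,\psi^\perp)$. Moreover
$\Psi'(\vp)=\Psi'(\vp^\perp)$, because the $e_j$ vanish outside $B$. So under
$\lambda\otimes\mu^I$ the conditional density of $(q,p)$ given
$(\vp^\perp,\psi^\perp)$ is proportional to $e^{-\mathfrak h}$, where
\[
 \mathfrak h(q,p)=\frac12\sum_{j\le M}(p_j^2+\kappa_jq_j^2)
 +U\Big(\vp^\perp+\sum_{j\le M}q_je_j\Big).
\]

By Proposition \ref{prop:wick}(b) and Lemma \ref{lem:shift}, for almost every $\vp$
the map $w\mapsto U(\vp+w)$ is a polynomial on $E_M$. Its derivative in the
direction $e_j$ is $\la\cN_g(\vp+w),e_j\ra$. It depends only on the restriction of
$w$ to $\{g>0\}$. Its part of top degree, $b_n\int gw^n$, is positive on nonzero
restrictions. Hence the polynomial is bounded below, $\mathfrak h$ has compact
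sublevel sets, and its Hamiltonian flow $(q(t),p(t))$ is global. Put
\[
 u^M(t)=\vp^\perp+\sum_{j\le M}q_j(t)e_j,\qquad
 \psi^M(t)=\psi^\perp+\sum_{j\le M}p_j(t)e_j .
\]
By Liouville's theorem, the law of $(\vp^\perp,\psi^\perp,q(t),p(t))$ does not
depend on $t$. Thus $(u^M(t),\psi^M(t))$ has law exactly $\lambda\otimes\mu^I$, for
all $t$ and $M$. For the same reason, at each $t$ we have almost surely
$q_j(t)=\kappa_j^{-1}I_{e_j}(u^M(t))$ and $p_j(t)=\psi^M(t)(e_j)$. For
$h\in\cH_0(B)$, Hamilton's equations now read
\begin{align}
 \la u^M(t)-u^M(s),h\ra&=\int_s^t\psi^M(\tau)(\Pi_Mh)\dd\tau,\label{eq:gal1}\\
 \la\psi^M(t)-\psi^M(s),h\ra&=-\int_s^t\Big[I_{\Pi_Mh}(u^M(\tau))
 +\la\cN_g(u^M(\tau)),\Pi_Mh\ra\Big]\dd\tau .\label{eq:gal2}
\end{align}

\emph{Step 3: tightness.} On $\cH_0(B)$ we have $\|h\|_{H^\delta}\le C\|h\|_\cH$. By
\eqref{eq:transfer} and Proposition \ref{prop:wick}(b), for $h\in\cH_0(B)$,
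\begin{equation}\label{eq:moments}
 \big\||\psi(h)|+|I_h(\vp)|+|\la\cN_g(\vp),h\ra|\big\|_{L^r(\lambda\otimes\mu^I)}
 \le C_r\|h\|_\cH .
\end{equation}
So \eqref{eq:gal1} and \eqref{eq:gal2} have $L^r$ norm at most
$C_r|t-s|\,\|h\|_\cH$, uniformly in $M$.

Fix $\eta\in C_c^\infty(B)$ and let $Y^M=(\eta e^Xu^M,\eta e^X\psi^M)$. Take for $h$
the real and imaginary parts of $\eta e^Xe^{i\zeta\cdot x}$, whose $\cH$ norms are
at most $C(1+|\zeta|)$. Integration over $\zeta\in\R^2$ gives, for $r\ge2$,
\[
 \|Y^M(t)-Y^M(s)\|_{L^r(H^{-3}\times H^{-3})}\le C_r|t-s| .
\]
The law of $Y^M(t)$ is independent of $M$ and $t$, and it has all moments in
$H^{-\delta/2}\times H^{-1-\delta/2}$. For the first component this follows from
Proposition \ref{prop:wick}(b). For the second it holds because its Fourier
transform is Gaussian with bounded variance. By interpolation there is $\theta>0$,
independent of $r$, such that
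\[
 \|Y^M(t)-Y^M(s)\|_{L^r(H^{-3\delta/4}\times H^{-1-3\delta/4})}\le C_r|t-s|^\theta .
\]
Apply this to a sequence of cut-offs $\eta$ exhausting $B$. Kolmogorov's criterion
and the Arzel\`a--Ascoli theorem show that the laws of $(u^M,\psi^M)|_B$ are tight
on $C(\R;\cX(B))$. Let $\mathbf Q$ be a subsequential limit, with canonical process
$(u,\dot u)$. It has the required marginals.

\emph{Step 4: the limit solves the equation.} For $\eta\in C_c^\infty(B)$ and small
$\e$, the function $\eta\vp_\e^{\circ k}$ depends only on $\vp|_B$. Proposition
\ref{prop:wick}(b), \eqref{eq:transfer} and Fubini's theorem show that,
$\mathbf Q$-almost surely,
\[
 \int_{-T}^T\|\eta(u_\e^{\circ k}-u^{\circ k})(t)\|_{W^{-\delta,4}}\dd t=O(\e^c)
 \qquad\text{for all }T .
\]
This is the convergence required in Definition \ref{def:sol}.

Fix $h\in\cT(B)$ and $t\in\R$. Approximating $Ah$ in $H^\delta$ by smooth functions
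shows that $I_h(\vp)=\la\vp,Ah\ra$ almost surely. Put
$\Theta(\vp)=\la\vp,Ah\ra+\la\cN_g(\vp),h\ra$, a $\lambda$-integrable Borel function
of $\vp|_B$, and consider
\[
 \mathcal R_\Theta(u,\dot u)=1\wedge\Big|\la\dot u(t)-\dot u(0),h\ra
 +\int_0^t\Theta(u(\tau))\dd\tau\Big| .
\]
By \eqref{eq:gal2} and \eqref{eq:moments}, the expectation of
$\mathcal R_\Theta(u^M,\psi^M)$ is at most $C|t|\,\|h-\Pi_Mh\|_\cH$, which tends to
zero.

Let $\Theta'$ be bounded and continuous on $H^{-\delta}_\loc(B)$. Then
$\mathcal R_{\Theta'}$ is bounded and continuous on path space. All the processes,
including the limit, have the same marginals. So replacing $\Theta$ by $\Theta'$
changes each expectation by at most $|t|\,\|\Theta-\Theta'\|_{L^1(\lambda)}$. It
follows that
\[
 \E_{\mathbf Q}\mathcal R_\Theta\le2|t|\,\|\Theta-\Theta'\|_{L^1(\lambda)} .
\]
Bounded continuous functions are dense in $L^1$ of a Borel probability measure on a
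metric space, so $\E_{\mathbf Q}\mathcal R_\Theta=0$. Thus \eqref{eq:weak2} holds
almost surely for the given $h$ and $t$. The same argument applied to
\eqref{eq:gal1} gives \eqref{eq:weak1}. By separability and continuity, both
identities hold almost surely for all $h$ and $t$ at once.
\end{proof}

\subsection{Passage to the whole plane}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $g:\R^2\to[0,1]$ be smooth, and let $\mathrm{Sol}_g(O)\subset C(\R;\cX(O))$ be
the set of solutions of \eqref{eq:NLW} in $O$. This is a Borel set. Indeed,
convergence of the Wick powers is a Cauchy condition that can be checked along
rational $\e$, and the weak equations need to be checked only for countably many
$h$ and $t$. Let $\cA_g$ be the set of initial values of elements of
$\mathrm{Sol}_g(\R^2)$, and put $\cA^\omega=\cA_1$.

(i) By Proposition \ref{prop:unique}, evaluation at time zero is injective on
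$\mathrm{Sol}_g(\R^2)$. It is also continuous. By the Lusin--Souslin theorem
\cite[Theorem 15.1]{Ke}, its image $\cA_g$ is Borel and its inverse is a Borel map.
For $z\in\cA^\omega$, let $\Phi_tz$ be the value at time $t$ of the solution
starting from $z$. A time translate of a solution is a solution. Hence
$\Phi_t\cA^\omega\subset\cA^\omega$, and uniqueness gives
$\Phi_{t+s}=\Phi_t\Phi_s$.

(ii) Apply Proposition \ref{prop:stationary} with constant $\Psi$, so that
$\lambda$ is equivalent to $\mu$. The resulting measure is carried by a
$\sigma$-compact subset of $\mathrm{Sol}_g(B_R)$. The initial values of this subset
form a $\sigma$-compact set $\mathcal K_R\subset\cX(B_R)$ of full measure for the
restriction of $\mu\otimes\mu^I$. Consequently, for every admissible measure,
almost every $z$ satisfies $z|_{B_R}\in\mathcal K_R$ for all $R\in\mathbb N$.

For such $z$, choose $y^R\in\mathrm{Sol}_g(B_R)$ with $y^R(0)=z|_{B_R}$. If $R<R'$,
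then $y^R$ and $y^{R'}$ agree on the cone $\{|x|+|t|<R\}$, by Proposition
\ref{prop:unique}. These cones exhaust $\R\times\R^2$, so the $y^R$ define a single
path. Each requirement of Definition \ref{def:sol} concerns a bounded cylinder
$[-T,T]\times B_r$, where this path equals some $y^R$. It is therefore a global
solution. Thus $\cA_g$ has full measure, for each $g$.

(iii) If $\nu$ is a Gibbs measure, then $\nu\otimes\mu^I$ is admissible, so it is
carried by $\cA^\omega$. Fix $t\in\R$, $r>0$ and an integer $R\ge r+|t|$. By
\eqref{eq:DLR} and Proposition \ref{prop:stationary}, there is a random element $y$
of $\mathrm{Sol}_1(B_R)$ whose law at each time is the restriction of
$\nu\otimes\mu^I$ to $B_R$. Given $y$, sample $z$ from the conditional law of
$\nu\otimes\mu^I$ given $z|_{B_R}=y(0)$. Then $z$ has law $\nu\otimes\mu^I$. By
Proposition \ref{prop:unique}, $\Phi_tz=y(t)$ on $B_r$ almost surely. So $\Phi_tz$
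and $z$ have the same law on $B_r$. Since $r$ is arbitrary, they have the same law.

(iv) By the proof of (ii), the set $\cA^\omega\cap\bigcap_L\cA_{g_L}$ has full
measure. For $z$ in this set, let $u$ and $u^L$ be the solutions of \eqref{eq:NLW}
with $g=1$ and $g=g_L$. They solve the same equation in $B_L$. If $L\ge R+T$, they
therefore agree on $[-T,T]\times B_R$. Proposition \ref{prop:approx} applied to
$u^L$ gives the claim.
\end{proof}

\subsection{The periodic case}\label{sec:torus}

Let now $\xi$ be a white noise on $\T^2$, and define $X,F,V$ by the formulas of
Section \ref{sec:AH}. The forms \eqref{eq:formeps} converge in norm on $H^1(\T^2)$,
and $e^{\pm X_\e}$ converges uniformly, in probability. Hence the operator
$\HH^\omega$ of the form $\mathcal E$ is the norm resolvent limit of
$-\Delta+\xi_\e+c_\e$. It is the operator of \cite{AlCh,BDZ}, up to a finite
additive constant that can be included in $V$.

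Choose $K\ge\|V\|_{L^\infty}$ and $m=V+K+1$, so that $A=\HH^\omega+K+1$. Define
$a_\e$ with the periodic Laplacian. For $g=1$ and $P(z)=z^4/4$, equation
\eqref{eq:reg} is then the regularized equation of \cite{BDZ}.

\begin{theorem}\label{thm:torus}
On $\T^2$, for every $P$ as above, the normalized measures $e^{-U_\e(1)}\mu$
converge in total variation to $\nu=\mathcal Z^{-1}e^{-U(1)}\mu$. Equation
\eqref{eq:NLW} with $g=1$ has unique global solutions on a Borel set of full
$\mu\otimes\mu^I$ measure. They define a one parameter group on this set which
preserves $\nu\otimes\mu^I$. For each initial value in the set and each $T$, the
solutions $u^\e$ of \eqref{eq:reg} exist on $[-T,T]$ for small $\e$, and
$u^\e-u\to0$ in $C([-T,T];H^{1-\delta}(\T^2))$.
\end{theorem}

\begin{proof}
Periodize the kernels $G$, $\rho_\e$ and $\mathcal J_s$. Lemma
\ref{lem:linear}(a),(b), Lemma \ref{lem:cov}, Proposition \ref{prop:wick} and Lemma
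\ref{lem:nelson} then hold with the same proofs, which gives the first assertion.
In Sections \ref{sec:local} and \ref{sec:global}, replace every ball by $\T^2$,
every cut-off by $1$, and Fourier integrals by Fourier series. All support
conditions become void. Proposition \ref{prop:unique} gives uniqueness for all
times. Proposition \ref{prop:stationary} with constant $\Psi$ gives global
solutions with law $\nu\otimes\mu^I$ at every time. The group is defined as in the
proof of Theorem \ref{thm:main}(i), and the convergence is Proposition
\ref{prop:approx}.
\end{proof}

\appendix
\section{Sobolev spaces and products}\label{app}

\begin{lemma}\label{lem:prod}
\begin{enumerate}[\upshape(a)]
\item Multiplication by a compactly supported element of $\cC^{1-}_\loc$ is bounded
on $H^s$ for $|s|<1$.
\item If $f$ is supported in a ball $B$ and $0\le j\le n$, then
\[
 \|fw_1\cdots w_j\|_{H^{-\delta}}\le C_B\|f\|_{W^{-\delta,4}}
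 \prod_{i=1}^j\|w_i\|_{H^{1-\delta}} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the standard product estimate $\cC^\alpha\times H^s\to H^s$ for
$|s|<\alpha$; see \cite[Chapter 2]{BCD}. For (b) we use the fractional Leibniz rule
\cite[Theorem 1.4]{GK} in the form
\[
 \|vw\|_{W^{\delta,r}}\le C\|v\|_{W^{\delta,r_1}}\|w\|_{W^{\delta,r_2}},\qquad
 \frac1r=\frac1{r_1}+\frac1{r_2},\quad 1<r,r_1,r_2<\infty .
\]
Since $\delta=1/(4n)$, Sobolev embedding gives $H^{1-\delta}\subset W^{\delta,4j}$
for $1\le j\le n$. Hence
\[
 \|hw_1\cdots w_j\|_{W^{\delta,4/3}}\le C\|h\|_{H^\delta}\prod_i\|w_i\|_{W^{\delta,4j}}
 \le C\|h\|_{H^\delta}\prod_i\|w_i\|_{H^{1-\delta}},
\]
and (b) follows by duality. For $j=0$, apply the case $j=1$ to a cut-off equal to
$1$ near $\overline B$.
\end{proof}

\begin{lemma}\label{lem:shift}
Let $l\in\{n-1,n\}$ and $w\in H^{1-\delta}$. Suppose that, along some sequence
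$\e\to0$, $\vp_\e^{\circ k}\to\vp^{\circ k}$ in $W^{-\delta,4}_\loc(O)$ for all
$k\le l$. Then, along this sequence and for $k\le l$,
\[
 (\vp+w)_\e^{\circ k}\to(\vp+w)^{\circ k}
 =\sum_{j=0}^k\binom kj\vp^{\circ j}w^{k-j}\qquad\text{in }H^{-\delta}_\loc(O).
\]
For $\chi\in C_c^\infty(O)$,
\[
 \|\chi(\cN_g(\vp+w)-\cN_g(\vp))\|_{H^{-\delta}}
 \le C\big(\|w\|_{H^{1-\delta}}+\|w\|_{H^{1-\delta}}^{n-1}\big)
 \sum_{j=0}^{n-2}\|\chi\vp^{\circ j}\|_{W^{-\delta,4}} .
\]
If $O=\R^2$ and $\chi=1$ on $\supp g$, the same bound holds for
$\|\cN_{g,\e}(\vp+w)-\cN_{g,\e}(\vp)\|_{H^{-\delta}}$, uniformly in $\e$, with
$\vp^{\circ j}_\e$ in place of $\vp^{\circ j}$.
\end{lemma}

\begin{proof}
The binomial formula for Hermite polynomials reads
\[
 (\vp+w)_\e^{\circ k}=\sum_{j=0}^k\binom kj\vp_\e^{\circ j}(\rho_\e*w)^{k-j}.
\]
Convolution with $\rho_\e$ is a contraction on each $H^s$ and tends strongly to the
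identity. All assertions now follow from Lemma \ref{lem:prod}, whose part (a)
handles the coefficients $gb_k$.
\end{proof}

\end{document}
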